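\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathcal H^n}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}

\title[Removability in codimension greater than two]{A short proof of
removability for Ricci bounds in codimension greater than two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Antonelli and Sz\'ekelyhidi proved that a closed $L^\infty$-Riemannian
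$n$-manifold is an $\RCD$ space if its Ricci curvature is bounded below off
a set of Minkowski codimension $>3-\frac1{n-1}$. We give a short proof,
based on one integration by parts for an auxiliary quasilinear equation.
It needs only Hausdorff codimension $>2$, which is sharp and answers a
question of theirs.

We also obtain their removable singularity theorems for Einstein metrics
and for two-sided Ricci bounds from a single weighted estimate.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper is about curvature conditions that are known away from a small
closed set, and about when they persist across it. Let $M^n$ be a closed
connected manifold. An \emph{$L^\infty$-Riemannian metric} on $M$ is a
measurable symmetric $2$-tensor $g$ with
\[
 \Lambda^{-1}h\le g\le\Lambda h
\]
for some smooth metric $h$ and some constant $\Lambda$. Whenever a
curvature condition is imposed outside a closed set $S$, it is understood
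that $g$ is smooth there.

Suppose first that $\Ric\ge Kg$ outside $S$. For $S$ of codimension at
least four, the completion of $(M\setminus S,g)$ is an $\RCD$ space by
Dai--Wang--Wang--Wei \cite{DWWW} and Honda--Sun \cite{HS}.
Antonelli--Sz\'ekelyhidi \cite[Theorem 1.1]{AS} weakened the hypothesis to
upper Minkowski codimension greater than $3-\frac1{n-1}$. The same
threshold occurs in the rigidity theorems of Wang--Wang--Xie \cite{WWX} and
Bi--Zhu \cite{BZ}. Our main purpose is to give a simpler proof of
\cite[Theorem 1.1]{AS}. The argument yields more.

\begin{theorem}\label{thm:RCD}
Let $n\ge2$ and $K\in\R$. Let $(M^n,g)$ be a closed $L^\infty$-Riemannian
manifold, and let $S\subset M$ be a closed set, either empty or of
Hausdorff dimension less than $n-2$. If $\Ric\ge Kg$ on $M\setminus S$,
then the metric completion of $(M\setminus S,g)$, with the measure $\Hn$,
is an $\RCD(K,n)$ space.
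\end{theorem}

Hausdorff dimension is at most upper Minkowski dimension, so this contains
\cite[Theorem 1.1]{AS} and answers \cite[Question 1.6]{AS} affirmatively.
Codimension two cannot be allowed, because of cone angles larger than
$2\pi$.

The difficulty is to find enough functions with bounded gradient in the
domain of the Laplacian. In \cite{AS} these are the eigenfunctions. Their
gradients are bounded by combining Moser iteration, the Cheng--Yau
estimate, an improved Kato inequality, a barrier built from two-sided Green
function bounds, and a mean value inequality. We use none of these steps.
We modify the equation $\lambda u-\Delta u=f$ where $|\nabla u|>1$, so that
it has the growth of the $p$-Laplacian with $p$ close to $1$. The Bochner
formula then makes an \emph{arbitrarily small} power of the gradient a
subsolution, and such a power is integrable enough for a cutoff argument to
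ignore $S$. It follows that the gradient never exceeds $1$, so the original
equation holds. The only outside inputs are classical interior regularity
on $M\setminus S$ and the Bochner characterization of $\RCD$ spaces.

Altering an equation for large gradients, and undoing the change by an a
priori bound, is an old device; compare Hartman--Stampacchia \cite{HaS}.
Bochner formulas for operators of $p$-Laplace type are also well known; see
Kotschwar--Ni \cite{KN}. Our contribution is to use the growth of the
operator to lower the codimension needed. The passage from gradient bounds
to the $\RCD$ condition follows Honda \cite{Ho}, with resolvents in place
of eigenfunctions.
\smallskip

The proof of Theorem \ref{thm:RCD} is entirely contained in Section
\ref{sec:RCD}. In the rest of the paper we simplify the other removability
results of \cite{AS}. For Einstein metrics, where the study of isolated
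singularities goes back to Bando--Kasue--Nakajima \cite{BKN} and
Smith--Yang \cite{SY}, we get the following.

\begin{theorem}\label{thm:Einstein}
For every $n\ge2$ there is $\eps(n)>0$ with the following property. Let
$(M^n,g)$ be a closed $L^\infty$-Riemannian manifold with $\Ric=Kg$ outside
a closed set $S$ of Assouad codimension greater than $2$ (Definition
\ref{def:codim}). Assume that
\begin{itemize}
\item[(a)] $n\le4$, or
\item[(b)] $(1-\eps(n))h\le g\le(1+\eps(n))h$ for some smooth metric $h$,
as is the case when $g$ is continuous.
\end{itemize}
Then $g$ extends to a smooth Einstein metric on $M$, for a smooth structure
that agrees with the given one on $M\setminus S$.
\end{theorem}

This contains \cite[Theorems 1.2 and 1.5]{AS}. There, the four-dimensional
statement requires codimension greater than $8/3$, and $\eps$ depends also
on the codimension. As in \cite{AS}, the result is deduced from a
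regularity theorem for $\RCD$ spaces. We write $X^{\rm reg}$ for the set of
points with tangent cone $\R^n$.

\begin{theorem}[{\cite[Theorem 1.4]{AS}, in local form}]\label{thm:ext}
Let $n\ge2$, let $(X,d,\Hn)$ be an $\RCD(K,n)$ space, let $V\subset X$ be
open, and let $\Sigma\subset X$ be closed with Assouad codimension greater
than $2$. Suppose that $V\setminus\Sigma$ is a smooth Riemannian manifold
with bounded Ricci curvature. Then $V\cap X^{\rm reg}$ is open, and it is a
$C^{1,\alpha}$-Riemannian manifold for every $\alpha<1$. If
$V\setminus\Sigma$ is Einstein, then $V\cap X^{\rm reg}$ is a smooth
Einstein manifold.
\end{theorem}

The proof in \cite{AS} rests on a subpower loss theorem for splitting maps
\cite[Theorem 3.1]{AS}, followed by a three-annulus lemma, a Campanato
iteration and an interpolation. We replace all four by one weighted bound
for the Hessian of a harmonic map, Proposition \ref{prop:weighted}. The
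subpower loss theorem is thus not needed. Since it is of independent
interest, we shorten its proof in the Appendix.
\smallskip

Unlike Section \ref{sec:RCD}, the weighted bound uses the size of the
singular set at every scale. This leaves the following open.

\begin{question}
Does Theorem \ref{thm:Einstein} hold for closed sets of Hausdorff
codimension greater than $2$?
\end{question}

\section{Extending the Bochner inequality across \texorpdfstring{$S$}{S}}
\label{sec:RCD}

\subsection{Preliminaries}

Let $M,g,S$ be as in Theorem \ref{thm:RCD}, and put $\Omega:=M\setminus S$.
Norms and integrals refer to $g$.

\begin{lemma}\label{lem:cutoff}
There are $s>2$ and Lipschitz functions $\eta_j:M\to[0,1]$, compactly
supported in $\Omega$, such that $\eta_j\to1$ on $\Omega$ and
$\|\nabla\eta_j\|_{L^s}\to0$.
\end{lemma}

\begin{proof}
If $S=\emptyset$, take $\eta_j=1$. Otherwise choose $s>2$ with
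$\dim_{\mathcal H}S<n-s$. Cover $S$ by finitely many $h$-balls
$B_{r_i}(x_i)$ with $x_i\in S$ and $\sum r_i^{n-s}\le1/j$, and set
\[
 \eta_j:=\min_i\min\{1,(d_h(x_i,\cdot)/r_i-1)_+\}.
\]
The radii tend to zero as $j\to\infty$, and
$\int|\nabla\eta_j|^s\le C\sum r_i^{n-s}\le C/j$.
\end{proof}

Let us identify the completion. Since $\mathcal H^{n-1}(S)=0$, almost every
translate of a segment in a chart misses $S$. Hence $\Omega$ is connected,
and its length distance $d$ is bi-Lipschitz equivalent to $d_h$. So the
completion is $M$ itself, and $\Hn=\vol_g$. The slope of a Lipschitz
function $f$ equals $|\nabla f|$ almost everywhere. Therefore the Cheeger
energy is the quadratic form $\frac12\int|\nabla f|^2$ on the usual space
$W^{1,2}(M)$. By Lemma \ref{lem:cutoff}, $C_c^\infty(\Omega)$ is dense in
this space. Finally, if $f\in W^{1,2}(M)$ and $|\nabla f|\le1$, then $f$
has a locally $1$-Lipschitz representative on $\Omega$, which is
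$1$-Lipschitz by the definition of $d$. This is the Sobolev-to-Lipschitz
property.

We use the standard characterization of $\RCD$ spaces, due to
Erbar--Kuwada--Sturm \cite{EKS} and Ambrosio--Mondino--Savar\'e \cite{AMS};
see \cite{CM} for the equivalence of $\RCD^*$ and $\RCD$.

\begin{theorem}\label{thm:BE}
Consider a compact length space with a finite measure of full support,
quadratic Cheeger energy, and the Sobolev-to-Lipschitz property. It is
$\RCD(K,n)$ provided that
\begin{equation}\label{eq:BE}
 \frac12\int|\nabla u|^2\Delta\varphi\ge
 \int\varphi\Big(\frac{(\Delta u)^2}{n}
 +\langle\nabla u,\nabla\Delta u\rangle+K|\nabla u|^2\Big)
\end{equation}
for all $u,\varphi\in D(\Delta)$ with $\Delta u\in W^{1,2}$, $\varphi\ge0$
and $\varphi,\Delta\varphi\in L^\infty$.
\end{theorem}

We also need interior regularity for quasilinear equations in Euclidean
domains; see Tolksdorf \cite[Theorem 1]{To}. Only the nondegenerate case is
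used.

\begin{theorem}\label{thm:To}
Let $p>1$, and let $\mathcal A(x,\xi)$ be smooth with $\mathcal A(x,0)=0$.
Suppose that $D_\xi\mathcal A$ is symmetric with eigenvalues comparable to
$(1+|\xi|)^{p-2}$, and that $|D_x\mathcal A|\le C(1+|\xi|)^{p-2}|\xi|$.
Then every bounded $v\in W^{1,p}$ with $\dv\mathcal A(x,Dv)\in L^\infty$ is
locally $C^{1,\alpha}$ for some $\alpha>0$.
\end{theorem}

\subsection{The proof of Theorem \ref{thm:RCD}}

Set $\lambda:=1+|K|$. Everything rests on the following estimate.

\begin{prop}\label{prop:resolvent}
Let $f\in C_c^\infty(\Omega)$, and let $u\in W^{1,2}(M)$ be the weak
solution of $\lambda u-\Delta u=f$. Then
$\|\nabla u\|_\infty\le\|\nabla f\|_\infty$.
\end{prop}

\begin{proof}
By homogeneity it suffices to show that $|\nabla f|\le1$ implies
$|\nabla u|\le1$.
\smallskip

\emph{Step 1: the modified equation.}
With $s$ as in Lemma \ref{lem:cutoff}, define $q\in(0,\frac14)$ by
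$4q+\frac2s=1$. Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $0$ on
$[0,1]$ and to $1$ on $[2,\infty)$, and put
$a(t):=\exp\big((q-1)\int_0^t\chi(\tau)\tau^{-1}d\tau\big)$. Then
$0<a\le1$ and
\begin{equation}\label{eq:a}
 a=1\ \text{ on }[0,1],\qquad q\le1+\frac{ta'(t)}{a(t)}\le1,\qquad
 a(t)=ct^{q-1}\ \text{ for }t\ge2 .
\end{equation}
Thus $F(t):=\int_0^t\tau a(\tau)\,d\tau$ is convex, increasing, and grows
like $t^{1+q}$. By the direct method, the functional
\[
 \int_M F(|\nabla v|)+\frac\lambda2\Big(v-\frac f\lambda\Big)^2
\]
has a minimizer $v$ in $W^{1,1+q}(M)\cap L^2(M)$. Truncation at
$\pm\|f\|_\infty/\lambda$ does not increase the functional, so we may take
$v$ bounded. It solves
\begin{equation}\label{eq:v}
 \dv\big(a(|\nabla v|)\nabla v\big)=\lambda v-f
\end{equation}
weakly on $M$. By \eqref{eq:a}, Theorem \ref{thm:To} applies in charts of
$\Omega$ with $p=1+q$, so $v\in C^{1,\alpha}$ locally in $\Omega$. The
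equation is then locally uniformly elliptic with smooth data. Difference
quotients and Schauder estimates give $v\in C^\infty(\Omega)$.
\smallskip

\emph{Step 2: the Bochner formula.}
On $\Omega$ write $t:=|\nabla v|$ and $a=a(t)$, and set
\[
 Y:=a\nabla v,\qquad A:=I+\frac{a'(t)}{t\,a}\,\nabla v\otimes\nabla v,
 \qquad w:=\int_1^{t}\tau a(\tau)^2\,d\tau .
\]
These are smooth, because $a$ is constant near $0$. By \eqref{eq:a},
\[
 qI\le A\le I,\qquad w_+\le Ct^{2q}.
\]
Differentiation gives $\nabla Y=aA\circ\nabla^2v$ and
$\nabla w=a^2\nabla^2v(\nabla v)$. Hence
\[
 \nabla_YY=A\nabla w,\qquad
 \tr(\nabla Y\circ\nabla Y)=a^2\big|A^{1/2}\,\nabla^2v\,A^{1/2}\big|^2\ge0 .
\]
Every smooth vector field satisfies
\[
 \dv(\nabla_YY)=\tr(\nabla Y\circ\nabla Y)
 +\langle Y,\nabla\dv Y\rangle+\Ric(Y,Y).
\]
Using \eqref{eq:v}, $|\nabla f|\le1$ and $a\le1$, we obtain
\begin{equation}\label{eq:sub}
 \dv(A\nabla w)\ge a(\lambda t^2-t)-|K|a^2t^2\ge at(t-1)
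 \qquad\text{on }\Omega .
\end{equation}

\emph{Step 3: integration by parts.}
Test \eqref{eq:sub} with $\eta_j^2w_+$. Completing the square and applying
H\"older's inequality,
\begin{align*}
 \int\eta_j^2w_+\,at(t-1)
 &\le-\int\eta_j^2\langle A\nabla w_+,\nabla w_+\rangle
     -2\int\eta_jw_+\langle A\nabla w_+,\nabla\eta_j\rangle\\
 &\le\int w_+^2|\nabla\eta_j|^2
 \le C\Big(\int|\nabla v|\Big)^{4q}\|\nabla\eta_j\|_{L^s}^2
 \longrightarrow0 .
\end{align*}
The function $w_+at(t-1)$ vanishes where $t\le1$ and is positive where
$t>1$. By Fatou's lemma, $|\nabla v|\le1$ on $\Omega$. Since $S$ is a null
set, $v\in W^{1,2}(M)$ and \eqref{eq:v} reads $\lambda v-\Delta v=f$. By
uniqueness $v=u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:RCD}]
It remains to check \eqref{eq:BE}. Suppose first that
$f:=\lambda u-\Delta u$ belongs to $C_c^\infty(\Omega)$. Then $u$ is smooth
on $\Omega$, and $u$ and $\Delta u$ are Lipschitz by Proposition
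\ref{prop:resolvent}. Let $e:=\frac12|\nabla u|^2$, and let $b$ be the
expression in parentheses in \eqref{eq:BE}. Both are bounded, and
$\Delta e\ge b$ on $\Omega$ by the Bochner formula. Testing with
$\eta_j^2e$ gives
\[
 \int\eta_j^2|\nabla e|^2\le4\int e^2|\nabla\eta_j|^2+2\int e|b|\le C .
\]
So $\eta_je$ is bounded in $W^{1,2}(M)$, and $e\in W^{1,2}(M)$. Testing
with $\eta_j\varphi$ gives
\[
 -\int\eta_j\langle\nabla e,\nabla\varphi\rangle
 -\int\varphi\langle\nabla e,\nabla\eta_j\rangle\ge\int\eta_j\varphi b .
\]
The second integral tends to zero, and in the limit we get \eqref{eq:BE}.

For general $u$ we have $f\in W^{1,2}(M)$. Choose
$f_k\in C_c^\infty(\Omega)$ converging to $f$ in $W^{1,2}$, and let
$u_k:=(\lambda-\Delta)^{-1}f_k$. Then $u_k\to u$ and
$\Delta u_k=\lambda u_k-f_k\to\Delta u$ in $W^{1,2}$. Thus \eqref{eq:BE}
passes from $u_k$ to $u$, and Theorem \ref{thm:BE} applies.
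\end{proof}

\begin{remark}
For harmonic functions, the improved Kato inequality makes
$|\nabla u|^\gamma$ a subsolution for $\gamma\ge\frac{n-2}{n-1}$. This is
the source of the threshold $2+\frac{n-2}{n-1}$ in \cite{AS}. In
\eqref{eq:sub} the exponent is $2q$, and we are free to choose it.
\end{remark}

\section{A weighted Hessian bound near regular points}\label{sec:weighted}

\subsection{Preliminary results}

\begin{definition}\label{def:codim}
A subset $\Sigma$ of an $n$-dimensional space has \emph{Assouad codimension
greater than $2$} if it is empty, or if there are $0\le c<n-2$ and
$L,r_0>0$ such that each set $\Sigma\cap B_r(y)$ with $r\le r_0$ can be
covered, for every $\sigma\in(0,1]$, by at most $L\sigma^{-c}$ balls of
radius $\sigma r$.
\end{definition}

We list the standard facts that we use. All $\RCD(K,n)$ spaces carry the
measure $\Hn$.

\begin{enumerate}
\item[(F1)] The Bishop and Bishop--Gromov inequalities, volume convergence
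and volume rigidity hold, and tangent cones are metric cones \cite{DPG}. In
particular, if balls $B_r(y_k)$ in $\RCD(-\delta_k,n)$ spaces converge to a
ball of $\R^n$, and $\delta_k,s_k\to0$, then the spaces rescaled by
$s_k^{-1}$ and pointed at $y_k$ converge to $\R^n$.

\item[(F2)] Bounded harmonic functions satisfy interior gradient estimates
\cite{Ji}. Along a convergent sequence of spaces, locally uniformly bounded
harmonic functions subconverge to a harmonic function, locally uniformly
and strongly in $W^{1,2}_{\rm loc}$. Every harmonic function on a ball of
the limit space is such a limit on any smaller ball \cite{AH}.

\item[(F3)] A smooth unit ball with $|\Ric|$ small and volume close to
$\omega_n$ has harmonic coordinates on a concentric ball of definite size,
with uniform $C^{1,1/2}$ bounds on $g_{ij}$ and $g^{ij}$ \cite{An}. In the
Einstein case all derivatives are bounded. By Schauder estimates, bounded
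harmonic functions have uniform interior $C^{2,1/2}$ bounds in these
coordinates.

\item[(F4)] On an $\RCD(-1,n)$ space the heat kernel satisfies
\[
 p_\tau(y,z)+\sqrt\tau\,|\nabla_yp_\tau(y,z)|
 \le\frac{C(n)}{\Hn(B_{\sqrt\tau}(y))}\,e^{-d(y,z)^2/(5\tau)}
 \qquad(0<\tau\le1),
\]
see \cite{JLZ}. For each ball $B_R(x)$ there is a cutoff $\phi$, equal to
$1$ on $B_R(x)$ and to $0$ outside $B_{2R}(x)$, with
$|\nabla\phi|+|\Delta\phi|\le C(n,R)$; see \cite[Lemma 3.1]{MN}.
\end{enumerate}

For a map $u=(u^1,\dots,u^n)$ with harmonic components we write
\[
 G_{ij}:=\langle\nabla u^i,\nabla u^j\rangle,\qquad
 H^2:=\sum_i|\nabla^2u^i|^2 .
\]
Where the metric is smooth, the Bochner and Koszul formulas read
\begin{gather}
 \Delta G_{ij}=2\langle\nabla^2u^i,\nabla^2u^j\rangle
 +2\Ric(\nabla u^i,\nabla u^j),\label{eq:Boch}\\
 2\nabla^2u^l(\nabla u^i,\nabla u^j)
 =\langle\nabla u^i,\nabla G_{jl}\rangle
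 +\langle\nabla u^j,\nabla G_{il}\rangle
 -\langle\nabla u^l,\nabla G_{ij}\rangle.\label{eq:Koszul}
\end{gather}
We always have $|\nabla G|\le C|\nabla u|H$. By \eqref{eq:Koszul},
\begin{equation}\label{eq:HG}
 H\le C(n)|\nabla G|\qquad\text{wherever }|G-I|\le\tfrac12 .
\end{equation}

For the rest of this section we are in the setting of Theorem
\ref{thm:ext}, and $x\in V\cap\Sigma$ is a regular point. In particular
$n\ge3$. Fix $0<\beta\le\frac1{2n}$ with $2+\beta<n-c$. We work in the
rescaled spaces $(X,kd,x)$ for large $k$; they converge to $\R^n$. In the
rescaled metric put
\[
 B_r:=B_r(x),\qquad\rho:=\dist(\cdot,\Sigma).
\]
Note that $\rho\le5$ on $B_5$. Constants $C$ do not depend on $k$. By (F2)
there are harmonic maps $u=u_k:B_6\to\R^n$, with $|\nabla u|\le C$, that
converge uniformly to the identity.

\begin{lemma}\label{lem:small}
We have
$\eps:=\sup_{B_5\setminus\Sigma}\big(\rho H+\rho|G-I|+|\Ric|\big)\to0$ as
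$k\to\infty$.
\end{lemma}

\begin{proof}
The Ricci term is $O(k^{-2})$. Take any $y_k\in B_5\setminus\Sigma$, put
$s_k:=\rho(y_k)$, and pass to a subsequence along which $s_k$ converges. If
the limit is positive, then by (F3) the maps converge to the identity in
$C^2$ near $y_k$. So $H$ and $|G-I|$ tend to zero at $y_k$.

If $s_k\to0$, then $\rho|G-I|\le Cs_k\to0$ at $y_k$. Rescale the metric and
the map $u-u(y_k)$ by $s_k^{-1}$. By (F1) and (F2), a subsequence converges
to a Lipschitz harmonic map on $\R^n$, which is linear by Liouville's
theorem. The rescaled unit ball about $y_k$ misses $\Sigma$. By (F3), the
norm $s_kH(y_k)$ of the rescaled Hessian tends to zero.
\end{proof}

For $y\in B_5$ define the potentials
$J_if(y):=\int_{B_5}f(z)\,d(y,z)^{i-n}\,d\Hn(z)$. The codimension
hypothesis enters through the next lemma.

\begin{lemma}\label{lem:pot}
We have $\int_{B_5}\rho^{-2-\beta}\le C$, and on $B_5\setminus\Sigma$
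\[
 J_1(\rho^{-2-\beta})\le C\rho^{-1-\beta},\qquad
 J_2(\rho^{-2-\beta})\le C\rho^{-\beta},\qquad
 J_3(\rho^{-2-\beta})\le C .
\]
\end{lemma}

\begin{proof}
Let $y\in B_5$ and $r\le10$. Definition \ref{def:codim} and the Bishop
inequality give $\Hn(B_r(y)\cap\{\rho<\sigma r\})\le C\sigma^{n-c}r^n$ for
$\sigma\le1$. Since $2+\beta<n-c$, summing over dyadic $\sigma$ gives
$\int_{B_r(y)}\rho^{-2-\beta}\le Cr^{n-2-\beta}$. Also $\rho\ge\rho(y)/2$
on $B_r(y)$ when $r\le\rho(y)/2$. Hence the annulus
$B_r(y)\setminus B_{r/2}(y)$ contributes at most
$Cr^i\max\{r,\rho(y)\}^{-2-\beta}$ to $J_i(\rho^{-2-\beta})(y)$. Now sum
over dyadic $r$.
\end{proof}

In particular $\rho^{-2}$ is integrable on $B_5$. The cutoffs
$\zeta_\delta:=\min\{1,(\rho/\delta-1)_+\}$ vanish near $\Sigma$ and
satisfy $|\nabla\zeta_\delta|\le2\rho^{-1}\mathbf 1_{\{\rho\le2\delta\}}$,
so
\begin{equation}\label{eq:cap}
 \|\nabla\zeta_\delta\|_{L^2(B_5)}\to0\qquad\text{as }\delta\to0 .
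\end{equation}

\begin{lemma}\label{lem:rep}
Almost everywhere on $B_2$,
\[
 |\nabla G|\le CJ_1(H^2+\eps\rho^{-1}),\qquad
 |G-I|\le CJ_2(H^2+\eps\rho^{-1}).
\]
\end{lemma}

\begin{proof}
Let $\phi$ be the cutoff in (F4) for $B_2$, and let $v:=\phi(G-I)$. By
\eqref{eq:Boch} and Lemma \ref{lem:small}, outside $\Sigma$ we have
$\Delta v=f$, where
\[
 |f|+|v|\le C(H^2+\eps\rho^{-1})\mathbf 1_{B_5},\qquad
 |\nabla v|\le C\rho^{-1}\mathbf 1_{B_5}.
\]
So $v$ is bounded, $\nabla v\in L^2$ and $f\in L^1$. Multiplying $v$ and
the test functions by $\zeta_\delta$ and using \eqref{eq:cap}, we see that
$v\in W^{1,2}(X)$ and that $\Delta v=f$ holds on $X$ against locally
Lipschitz test functions. Testing with the heat kernel gives
\[
 v=P_1v-\int_0^1P_\tau f\,d\tau,
\]
where $P_\tau$ is the heat semigroup. For $y\in B_2$ and $\tau\le1$ we have
$\Hn(B_{\sqrt\tau}(y))\ge\tau^{n/2}/C$. Since $n\ge3$, (F4) yields
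\[
 \int_0^1p_\tau(y,z)\,d\tau\le Cd(y,z)^{2-n},\qquad
 \int_0^1|\nabla_yp_\tau(y,z)|\,d\tau\le Cd(y,z)^{1-n}.
\]
It also yields $|P_1v|+|\nabla P_1v|\le C\|v\|_{L^1}\le CJ_i|v|$ on $B_2$,
for $i=1,2$. As $v=G-I$ on $B_2$, the lemma follows.
\end{proof}

\subsection{The weighted estimate}

Lemma \ref{lem:rep} and \eqref{eq:HG} bound $H$ by a potential of $H^2$,
and $H^2\le\eps H/\rho$. This term can be absorbed, but only where $G$ is
known to be close to $I$. We therefore approach $\Sigma$ one scale at a
time, with a weight that asks for nothing beyond Lemma \ref{lem:small} in
the region not yet reached.

\begin{prop}\label{prop:weighted}
For large $k$ we have $H\le\rho^{-\beta}$ and $|G-I|\le C\eps$ on
$B_{1/2}\setminus\Sigma$.
\end{prop}

\begin{proof}
For $0<t\le1$ define, on $B_5\setminus\Sigma$,
\[
 \ell_t:=t+\dist(\cdot,\Sigma\cap\overline B_1),\qquad
 \theta_t:=\ell_t\,\rho^{-\beta},\qquad
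 N_t:=\sup\frac{\rho H}{\theta_t},\qquad E_t:=\{\theta_t<1\}.
\]
By Lemma \ref{lem:small}, $N_t$ is finite. Since $\rho\le\ell_t$, we have
$\ell_t<1$ on $E_t$. Thus $E_t\subset B_2$ and $E_1=\emptyset$. The
constants below do not depend on $t$.

From $\rho H\le\eps$, $\rho H\le N_t\theta_t$ and $\rho\le\min\{5,\ell_t\}$
we get
\[
 H^2+\eps\rho^{-1}\le C\eps(1+N_t)\,\ell_t\,\rho^{-2-\beta}.
\]
Since $\ell_t(z)\le\ell_t(y)+d(y,z)$,
\[
 J_i(\ell_t\rho^{-2-\beta})\le
 \ell_t\,J_i(\rho^{-2-\beta})+J_{i+1}(\rho^{-2-\beta}).
\]
Lemmas \ref{lem:pot} and \ref{lem:rep} now give
\begin{equation}\label{eq:two}
 \rho|\nabla G|\le C\eps(1+N_t)\,\theta_t,\qquad
 |G-I|\le C\eps(1+N_t)(1+\theta_t)
\end{equation}
almost everywhere on $B_2\setminus\Sigma$, and then everywhere there by
continuity.

Suppose that $|G-I|\le\frac12$ on $E_t$; this is vacuous for $t=1$. On
$E_t$, \eqref{eq:HG} and \eqref{eq:two} give
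$\rho H\le C\eps(1+N_t)\theta_t$. Outside $E_t$ we have
$\rho H\le\eps\le\eps\theta_t$. Hence $N_t\le C\eps(1+N_t)$, and so
$N_t\le1$ once $\eps$ is small. On $E_{t/2}$ we have
$\theta_t\le2\theta_{t/2}<2$, so \eqref{eq:two} gives
$|G-I|\le6C\eps\le\frac12$ there.

By induction, $N_t\le1$ for $t=1,\frac12,\frac14,\dots$. Since
$x\in\Sigma$, we have $\ell_t=t+\rho$ on $B_{1/2}$, and so
$\theta_t\to\rho^{1-\beta}\le1$ there as $t\to0$. The two bounds follow
from $N_t\le1$ and \eqref{eq:two}.
\end{proof}

\section{The proofs of Theorems \ref{thm:ext} and \ref{thm:Einstein}}

\begin{proof}[Proof of Theorem \ref{thm:ext}]
Points of $V\setminus\Sigma$ have smooth harmonic charts. Let
$x\in V\cap\Sigma$ be regular, and keep the notation of Section
\ref{sec:weighted}.

We claim that for large $k$ we have $|u(y)-u(z)|\ge\frac12d(y,z)$ on
$B_{1/4}$. Otherwise there are pairs $y_k,z_k$ violating this, and
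$s_k:=d(y_k,z_k)\to0$ because $u_k$ converges to the identity. Rescale the
metric and $u-u(y_k)$ by $s_k^{-1}$. As in Lemma \ref{lem:small}, a
subsequence converges to a linear map of $\R^n$. Its Gram matrix is $I$, by
Proposition \ref{prop:weighted} and strong convergence. So it is an
isometry, which contradicts the choice of $y_k,z_k$.

A regular point has a neighborhood which is a topological $n$-manifold, by
the Reifenberg theorem \cite{CC,KM}. Fix a large $k$. By invariance of
domain, $u$ is a bi-Lipschitz map of $B_{1/4}$ onto an open set
$U\subset\R^n$. Away from $\Sigma$ it is a smooth harmonic chart, in which
$g^{ij}=G_{ij}$ is uniformly elliptic. There \eqref{eq:Boch} and
\eqref{eq:Koszul} give
\begin{equation}\label{eq:chart}
 \partial_a\big(\sqrt{\det g}\,g^{ab}\partial_bg^{ij}\big)
 =Q^{ij}(g,\partial g)+2\sqrt{\det g}\,\Ric^{ij},
\end{equation}
with $Q$ smooth in $g$ and quadratic in $\partial g$. By Proposition
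\ref{prop:weighted}, $|\partial g|\le C\rho^{-\beta}$, which lies in
$L^{4n}(U)$ because $4n\beta\le2$. Using \eqref{eq:cap}, we conclude that
$g\in W^{1,4n}(U)$ and that \eqref{eq:chart} holds weakly on all of $U$. In
particular $g$ is locally $C^{3/4}$.

Weak solutions of a uniformly elliptic equation in divergence form, with
$C^\alpha$ coefficients and right-hand side in $L^{n/(1-\alpha)}$, are
locally $C^{1,\alpha}$ \cite[Theorem 3.13]{HL}. We apply this first with
$\alpha=\frac12$. The right-hand side of \eqref{eq:chart} is then locally
bounded, and we apply it again with any $\alpha<1$. In the Einstein case
$\Ric^{ij}$ is a constant multiple of $g^{ij}$, and Schauder estimates show
that $g$ is smooth.

Let $\bar d$ be the distance of the extended metric. Since
$\mathcal H^{n-1}(\Sigma)=0$, polygonal paths in $U$ can be moved off the
image of $\Sigma$ with an arbitrarily small change of length. Hence
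$d\le\bar d$. For small $r$, the function $(r-\bar d(y,\cdot))_+$ is
$1$-Lipschitz on $X$ by the Sobolev-to-Lipschitz property. Hence $d=\bar d$
locally. In particular all points of $B_{1/4}$ are regular, so
$V\cap X^{\rm reg}$ is open. Finally, the transition maps between our
charts have harmonic components. They are therefore $C^{2,\alpha}$, and
smooth in the Einstein case.
\end{proof}

The remaining deduction is the tangent cone argument of \cite{AS}, arranged
so that both cases are treated together.

\begin{proof}[Proof of Theorem \ref{thm:Einstein}]
We may assume that $S\neq\emptyset$, so that $n\ge3$. By Theorem
\ref{thm:RCD}, $(M,d,\Hn)$ is an $\RCD(K,n)$ space. By Theorem
\ref{thm:ext} it suffices to show that all its points are regular. Suppose
not.

Consider all pointed limits of $(M,r_i^{-1}d,x_i)$ with $r_i\to0$. They are
$\RCD(0,n)$ spaces bi-Lipschitz to $\R^n$, and this family is closed under
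taking tangent cones. Among its non-Euclidean members of the form
$Y=\R^j\times C(Z)$, choose one with $j$ maximal. Tangent cones of $Y$ at
points outside $\R^j\times\{o\}$ split off $\R^{j+1}$, so they are
Euclidean. Thus the singular set of $Y$ is exactly $\R^j\times\{o\}$.

The rescaled copies of $S$ subconverge to a closed set $S'\subset Y$,
possibly empty, of Assouad codimension greater than $2$. Outside $S'$, the
space $Y$ is locally a noncollapsed limit of smooth Einstein metrics. By
(F3), $Y^{\rm reg}\setminus S'$ is smooth and Ricci flat. By the
codimension four theorem of Cheeger--Naber \cite{CN}, applied locally, the
singular points outside $S'$ form a set of Hausdorff dimension at most
$n-4$. Hence $j<n-2$, that is, $m:=n-j-1\ge2$.

By Theorem \ref{thm:ext} with $V=Y^{\rm reg}$, all of $Y^{\rm reg}$ is
smooth and Ricci flat. The coordinates of $\R^j$ and the squared radius of
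$C(Z)$ have constant Laplacian, so they are smooth there, and $Z$ is a
regular level set of these functions. Thus $Z$ is a closed connected
$m$-manifold with $\Ric_Z=(m-1)g_Z$. We show that $Z$ is the round sphere,
which contradicts the choice of $Y$.

In case (a) we have $m\le3$, so $Z$ is a spherical space form. If $j=0$,
then $Z$ is homotopy equivalent to $\R^n\setminus\{0\}$, hence simply
connected. If $j=1$, then $m=2$ and $\R^2\times Z$ is homeomorphic to an
open subset of $\R^4$, so $Z$ is orientable. In both cases $Z=\mathbb S^m$.

In case (b), the bi-Lipschitz constant of $Y$ gives
$\vol Z\ge(1-C(n)\eps(n))\vol\mathbb S^m$. Einstein manifolds with
$\Ric=m-1$ whose volumes tend to $\vol\mathbb S^m$ converge smoothly to the
round sphere \cite[Theorem 1.2]{An}. So for small $\eps(n)$, $Z$ is a
sphere with an Einstein metric of positive curvature operator. Such a
metric has constant curvature, by Tachibana \cite{Ta}.
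\end{proof}

\appendix

\section{Subpower loss for splitting maps}

The following result is not used above. We keep the strategy of \cite{AS}:
blow up at the worst radius, and apply a monotonicity formula to the limit.
There are two shortcuts. We arrange for the defect to have a sign, so that
weak convergence of measures suffices, and we read off the conservation law
from the trace of \eqref{eq:Koszul}.

\begin{theorem}[{\cite[Theorem 3.1]{AS}}]
Given $n\ge2$ and $\kappa>0$, there are $\eps,C>0$ as follows. Let
$(X,d,\Hn)$ be $\RCD(-\eta,n)$ with $\eta\ge0$, let $u:B_2(x)\to\R^n$ be
harmonic, and put $D:=\fint_{B_1(x)}|G-I|$. If $D+\eta\le\eps$, then
$\fint_{B_r(x)}|G-I|\le Cr^{-\kappa}(D+\eta)$ for all $0<r<\frac14$.
\end{theorem}

\begin{proof}
We may assume $\eta>0$. We use the calculus of \cite{Gi}, in which
\eqref{eq:Koszul} holds almost everywhere and
\begin{equation}\label{eq:BochRCD}
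 \Delta G(\xi,\xi)\ge2|\nabla^2(\xi\cdot u)|^2-2\eta\,G(\xi,\xi)
\end{equation}
holds weakly for every $\xi\in\R^n$. Also $\tr\nabla^2u^l=\Delta u^l=0$, by
\cite[Theorem 1.12]{DPG}.
\smallskip

\emph{Step 1: a defect with a sign.}
For $|\xi|=1$, the function $z:=(G(\xi,\xi)-1)_++\eta$ satisfies
$\Delta z\ge-2z$. The mean value inequality gives $G\le(1+b)I$ on
$B_{1/2}$, where $b:=C(n)(D+\eta)\ge D+\eta$. On this ball set
\[
 P:=(1+2b)I-G\ge bI,\qquad w:=\tr P,\qquad a(r):=\fint_{B_r}w .
\]
Then $b\le w\le C$, $|G-I|\le Cw$, and $a(r)\le Cr^{-n}b$.

If the theorem fails, there is a sequence of examples with $b\to0$ and
$\max_{r\le1/4}r^\kappa a(r)/b\to\infty$. The maximizing radii $r_k$ tend
to zero. Put $a_k:=a(r_k)$, and rescale the metric and $u-u(x)$ by
$r_k^{-1}$. The constant $\eta$ becomes $\eta r_k^2=o(a_k)$, and
\begin{equation}\label{eq:decay}
 \fint_{B_1}w=a_k,\qquad\fint_{B_R}w\le R^{-\kappa}a_k
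 \quad\text{for }R\le\frac1{4r_k}.
\end{equation}
Before rescaling, a ball of fixed radius about $x$ converges to a Euclidean
ball, by the almost splitting theorem \cite[Theorem 3.8]{BNS}. (The
required Hessian bound comes from testing \eqref{eq:BochRCD} with a
cutoff.) By (F1) and (F2), the rescaled spaces converge to $\R^n$, and the
maps subconverge strongly to a linear map. Letting $R\to\infty$ in
\eqref{eq:decay} shows that its Gram matrix is $I$. So $a_k\to0$, and we
may take the limit map to be the identity.
\smallskip

\emph{Step 2: the limit equations.}
Testing the trace of \eqref{eq:BochRCD} with a cutoff gives
$\int_{B_R}H^2\le C_Ra_k$. Since $|\nabla w|\le CH$ and $w^2\le Cw$, the
Sobolev inequality gives $\int_{B_R}w^{2\gamma}\le C_Ra_k^\gamma$ for some
$\gamma>1$. As $w^2\le\tau w+\tau^{2-2\gamma}w^{2\gamma}$ for every
$\tau>0$, it follows that
\begin{equation}\label{eq:errors}
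 \int_{B_R}w^2=o(a_k),\qquad\int_{B_R}wH=o(a_k).
\end{equation}
By \eqref{eq:decay}, the measures $a_k^{-1}P\,\Hn$ subconverge weakly to a
positive semidefinite matrix-valued measure $Q$ on $\R^n$ with
\begin{equation}\label{eq:Q}
 \tr Q\ne0,\qquad\tr Q(B_R)\le\omega_nR^{n-\kappa}.
\end{equation}

For $\psi\in C_c^\infty(\R^n)$, regard $\psi(u)$ as a function with compact
support in a fixed large ball. Its Laplacian is
$\sum G_{ij}\partial_i\partial_j\psi(u)$. Test \eqref{eq:BochRCD} with
$\psi(u)$ for $\psi\ge0$, divide by $a_k$, and use \eqref{eq:errors} to
replace $G_{ij}$ by $\delta_{ij}$. In the limit, $\nu:=-\Delta Q$ is
positive semidefinite.

Next, put $i=j$ in \eqref{eq:Koszul} and sum. Since $\nabla^2u^l$ is
trace-free,
\[
 \sum_i\big\langle\nabla u^i,\nabla(P_{il}-\tfrac12w\delta_{il})\big\rangle
 =\Big\langle\nabla^2u^l,\ g-\sum_idu^i\otimes du^i\Big\rangle .
\]
The tensor $\sum du^i\otimes du^i$ has the same eigenvalues as $G$, so the
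right-hand side is bounded by $CwH$. Multiply by $\psi(u)/a_k$, integrate
by parts using $\Delta u^i=0$, and apply \eqref{eq:errors}. In the limit,
$\dv\big(Q-\frac12(\tr Q)I\big)=0$.
\smallskip

\emph{Step 3: a Liouville argument.}
Mollify $Q$. This preserves the conclusions of Step 2, with the bound in
\eqref{eq:Q} holding up to a constant for $R\ge1$. The tensor
$T:=\frac12(\tr\nu)I-\nu$ is divergence-free. With
$\mu(R):=\int_{B_R}\tr\nu$, the divergence theorem for the field
$y\mapsto T(y)y$ gives
\[
 \frac{n-2}2\mu(R)=R\int_{\partial B_R}T(\partial_r,\partial_r)
 \le\frac R2\mu'(R).
\]
So $R^{2-n}\mu(R)$ is nondecreasing. The mean of $\tr Q$ over
$\partial B_R$ has derivative $-\mu(R)/(n\omega_nR^{n-1})$. Unless
$\mu\equiv0$, this is at most $-c/R$ for large $R$ and some $c>0$, which is
impossible because $\tr Q\ge0$. Hence $\tr Q$ is harmonic and nonnegative,
and so constant. This contradicts \eqref{eq:Q}.
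\end{proof}

\end{document}
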